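\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{openproblem}{Open Problem}

\newcommand{\W}{\mathrm{W}[1]}
\newcommand{\FPT}{\mathrm{FPT}}
\newcommand{\ex}{\mathsf{e}}
\newcommand{\first}{\mathrm{first}}
\newcommand{\Explore}{\textsc{Explore}}
\newcommand{\Test}{\textsc{Test}}
\newcommand{\Find}{\textsc{Find}}

\title{The Parameterized Inapproximability Hypothesis\\ from the Smoothed Hardness of $k$-Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Parameterized Inapproximability Hypothesis (PIH) says that no FPT algorithm can tell a satisfiable $2$-CSP on $k$ variables from one in which a constant fraction of the constraints must fail. It is the parameterized analogue of the PCP theorem. Its known derivations from ETH and Gap-ETH became vacuous when those hypotheses were refuted in 2026, and the recent gap-producing reductions for $k$-Clique do not imply it.

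We derive PIH from the hardness of \emph{exact} $k$-Clique under slight random perturbation. An adversary chooses any $n$-vertex graph, and every missing edge is then added with probability $n^{-\delta}$. We prove that if PIH fails, then $k$-Clique on these graphs is solvable in time $n^{O(\sqrt\delta\,k+1)}$. In the other direction, the worst-case Clique Hypothesis implies that exponent $\Omega(\delta k)$ is necessary. In particular, PIH holds unless $k$-Clique on Erd\H os--R\'enyi graphs at the threshold is solvable in time $n^{O(\sqrt k)}$. The same reduction shows that, if noise $n^{-O(1/k)}$ leaves the exponent linear in $k$, then distinguishing clique number $K$ from clique number $s$ takes time $N^{\Omega(s)}$ on $N$-vertex graphs for every $K>s$. This is optimal.

The proof is elementary. It rests on a dichotomy for \emph{near-cliques}: either they are so spread out that the noise completes one of them, or random sampling and a short branching procedure get rid of them. Whether PIH follows from $\W\ne\FPT$ remains open.
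\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of \emph{$2$-CSP} consists of variables with finite domains and of constraints on pairs of variables. When the number of variables is the parameter, deciding satisfiability is equivalent to $k$-Clique, and hence $\W$-complete. The \emph{Parameterized Inapproximability Hypothesis} (PIH) of Lokshtanov, Ramanujan, Saurabh and Zehavi~\cite{LRSZ20} asserts that the problem stays intractable in the presence of a constant gap. It is the source of hardness of approximation for Directed Odd Cycle Transversal, $k$-Max-Coverage and $k$-Median, among others~\cite{LRSZ20,KLM24}. Chen, Feng, Laekhanukit and Liu~\cite{CFLL25} single out two questions about basing a gap on the hardness of exact $k$-Clique: the total FPT-inapproximability of $k$-Clique, and PIH.

The first question has seen steady progress. Under $\W\ne\FPT$, Lin~\cite{Lin21} excluded constant ratios, and the ratio was raised to $k^{o(1)}$ in~\cite{KK22,CFLL25} and to $k^{1-\varepsilon}$ by Chen, Laekhanukit and Zheng~\cite{CLZ26}. Total inapproximability was then obtained from the \emph{Clique Hypothesis}, which denies $k$-Clique an $n^{o(k)}$-time algorithm~\cite{Note26}. None of these results gives PIH, because a graph without large cliques may well contain $k$ vertices among which almost all pairs are adjacent.

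The second question has lost ground. PIH was known to follow from Gap-ETH~\cite{CCK20} and, by a theorem of Guruswami, Lin, Ren, Sun and Wu~\cite{GLRSW24}, from ETH. Subexponential algorithms for $3$-SAT~\cite{Ope26,Cla26} have now refuted both. The other derivations that we know of start from an assumption that postulates a gap: a nearly linear exponent for approximating $k$-Clique~\cite{LRSW22}, a strong form of the planted clique conjecture~\cite{MRS21}, or the Maximum Span Hypothesis~\cite{KK25}.

In this paper we derive PIH from an assumption about the exact problem, formulated in the smoothed model of Spielman and Teng~\cite{ST04}. An adversary picks an arbitrary graph, and each non-edge is turned into an edge with probability $n^{-\delta}$. The algorithm sees only the resulting graph, about which nothing is promised. Let $\ex(k,\delta)$ be the optimal exponent of $n$ for finding a $k$-clique in this model. Our main result (Theorem~\ref{thm:pih}) is that
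\[
\text{PIH fails}\quad\Longrightarrow\quad \ex(k,\delta)=O\big(\sqrt\delta\,k+1\big)\quad\text{for all $k$ and $\delta$.}
\]
So if PIH is false, then the hardness of $k$-Clique is brittle: every instance becomes much easier once a vanishing fraction of random edges is added to it.

Two comparisons locate the assumption. First, for each \emph{fixed} $\delta$, the statement that $\ex(k,\delta)$ grows linearly in $k$ is equivalent to the worst-case Clique Hypothesis for randomized algorithms. That hypothesis gives the slope $\Omega(\delta)$ (Proposition~\ref{prop:padding}), and PIH follows as soon as the slope is not $O(\sqrt\delta)$. Second, the adversary may pick the empty graph. This gives the Erd\H os--R\'enyi graph $G(n,n^{-2/(k-1)})$ at the threshold for $k$-cliques. All known algorithms for it have exponent linear in $k$, and Rossman~\cite{Ros08,Ros14} proved that bounded-depth circuits and monotone circuits need size $n^{\Omega(k)}$. We need only that the exponent is not $O(\sqrt k)$.

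Our reduction also restores the optimal running time bound that Chalermsook et al.~\cite{CCK20} had proved under Gap-ETH: detecting more than $s$ mutually adjacent vertices takes time $N^{\Omega(s)}$, however large a clique is promised (Theorem~\ref{thm:enum}). Table~\ref{tab:comparison} summarizes the situation. We stress that we do not prove PIH from $\W\ne\FPT$, nor from the worst-case Clique Hypothesis.

\begin{table}[ht]
\centering\small
\begin{tabular}{c|c|c}
Work & Assumption & Conclusion\\\hline
\cite{CCK20} & Gap-ETH (refuted) & PIH; time $N^{\Omega(s)}$ for $(K,s)$-Gap Clique\\
\cite{GLRSW24} & ETH (refuted) & PIH\\
\cite{LRSW22} & constant-gap $k$-Clique is not in time $n^{O(k/\log k)}$ & PIH\\
\cite{CLZ26} & $\W\neq\FPT$ & ratio $k^{1-\varepsilon}$ for $k$-Clique\\
\cite{Note26} & Clique Hypothesis & time $N^{\Omega(s^{1/4})}$ for $(K,s)$-Gap Clique\\\hline
This paper & $\ex(k,\delta)\ne O(\sqrt\delta\,k+1)$ & PIH\\
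This paper & $\ex(k,C/k)\ne o(k)$ for some $C$ & time $N^{\Omega(s)}$ for $(K,s)$-Gap Clique
\end{tabular}
\caption{Assumptions and conclusions. The exponent $s^{1/4}$ is implicit in the parameters of~\cite{Note26}.}
\label{tab:comparison}
\end{table}

The closest precursor of our approach is the work of Applebaum~\cite{App17}, who derived Gap-ETH from the exponential hardness of CSPs whose almost-satisfying assignments are not much more numerous than their satisfying ones. A perturbed graph need not have this property. The adversary can supply a huge number of near-cliques that the noise never completes, and most of our work goes into handling them. For this we use spread families, as in the work on sunflowers and thresholds~\cite{ALWZ21,FKNP21}. Spread structures together with sprinkled edges also appear in Rossman's monotone lower bound~\cite{Ros14}. A connection between smoothed analysis and property testing, for constant noise, was observed in~\cite{ST03}. The two reductions in Section~\ref{sec:lower} adapt known constructions, which we credit there.

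\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a graph on a linearly ordered set $V$ of $n$ vertices. The numbers $k\ge2$, $d\ge 1$ and the rational $\delta\in(0,1]$ are fixed while $n\to\infty$. Constants hidden in $O(\cdot)$ may depend on them, except in exponents and in bounds on $\ex(k,\delta)$. We write $G^{+p}$ for the random graph obtained from $G$ by adding each non-edge independently with probability $p$.

A \emph{box} is a tuple $D=(D_i)_{i\in I}$ of pairwise disjoint subsets of $V$, where $I\subseteq[k]$. A \emph{partial transversal} with \emph{index set} $I'\subseteq I$ consists of one vertex from $D_i$ for each $i\in I'$. It is a \emph{transversal} if $I'=I$. A \emph{clique in $D$} is a transversal whose vertices are pairwise adjacent, and a \emph{partial clique} is a partial transversal with this property. For a partial clique $J$, the box $D/J$ consists of those sets $D_i$ that $J$ does not meet, each restricted to the common neighbors of $J$ in $G$.

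For $Y\subseteq V$, let $M(Y)$ be the set of non-adjacent pairs inside $Y$.

\begin{definition}\label{def:near}
A transversal $Y$ is a \emph{$d$-near-clique} if the graph $(Y,M(Y))$ is $d$-degenerate, that is, each of its nonempty subgraphs has a vertex of degree at most $d$. A \emph{$d$-oracle} is an algorithm that takes $G$ and a box of at most $k$ nonempty sets, accepts if the box contains a clique, and rejects if the box contains no $d$-near-clique.
\end{definition}

If $Y$ is a $d$-near-clique, then removing vertices of minimum degree one at a time shows that
\begin{equation}\label{eq:sparse}
|M(Z)|\le d\,|Z|\qquad\text{for all }Z\subseteq Y.
\end{equation}

\subsection{Parameterized Complexity}

The \emph{value} of a $2$-CSP instance is the largest fraction of its constraints that one assignment satisfies. An \emph{FPT algorithm} for $2$-CSP runs in time $f(m)N^{c}$, where $m$ is the number of variables, $N$ is the size of the instance, and $c$ is a constant. We use the decision form of PIH and allow bounded-error randomized algorithms. This form implies the deterministic form and the search form.

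\begin{hypothesis}[PIH]\label{hyp:pih}
For some $\varepsilon>0$, no FPT algorithm distinguishes $2$-CSP instances of value $1$ from instances of value at most $1-\varepsilon$.
\end{hypothesis}

In \emph{$(K,s)$-Gap Clique}, a graph must be accepted if it has a $K$-clique and rejected if its clique number is at most $s$.

Let $\ex(k)$ be the infimum of all $a$ for which some randomized $O(n^a)$-time algorithm finds a $k$-clique with probability at least $2/3$ in every graph that has one. By the \emph{Clique Hypothesis} we mean the statement $\limsup_k \ex(k)/k>0$.

\subsection{Smoothed Complexity}

\begin{definition}\label{def:smoothed}
A randomized algorithm \emph{solves $k$-Clique at noise $n^{-\delta}$} if on every graph it outputs a $k$-clique of that graph, or ``no'', or ``?'', and if for some sequence $\varepsilon_n\to0$ the following hold.
\begin{enumerate}
\item[(S1)] On every $n$-vertex graph with a $k$-clique, it outputs ``no'' with probability at most $\varepsilon_n$.
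\item[(S2)] For every $n$-vertex graph $G_0$, on the input $G_0^{+p}$ with $p=n^{-\delta}$ it outputs ``?'' with probability at most $\varepsilon_n$. This probability is over the noise and the coins.
\end{enumerate}
We let $\ex(k,\delta)$ be the infimum of all $a$ for which such an algorithm runs in time $O(n^a)$ on every input.
\end{definition}

Thus the algorithm may give up on rare graphs, but there is no graph on which it is likely to be wrong. Condition (S2) extends to every $p\ge n^{-\delta}$, since the surplus noise can be made part of $G_0$. Hence $\ex(k,\delta)$ is non-decreasing in $\delta$. It also extends to the model in which every pair is \emph{flipped} with probability $p\in[n^{-\delta},1/2]$. Indeed, flipping amounts to deleting each edge with probability $p/(1-p)$ and then applying $(\cdot)^{+p}$.

The following is the natural smoothed version of the Clique Hypothesis. Theorem~\ref{thm:pih} needs considerably less.

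\begin{hypothesis}[Smoothed Clique Hypothesis]\label{hyp:smooth}
There is a $\gamma>0$ such that for every $\delta$ we have $\ex(k,\delta)\ge\gamma k$ for infinitely many $k$.
\end{hypothesis}

\section{Overview of Our Proof}\label{sec:overview}

\paragraph{Informal discussion.}
Suppose that PIH fails. Group the $k$ vertices of a candidate clique into overlapping blocks of about $k/d$ vertices, and check a random block. This gives a $2$-CSP with domains of size $n^{O(k/d+1)}$. The check catches every candidate that is not a $d$-near-clique with constant probability, so an algorithm for gap $2$-CSP becomes a fast $d$-oracle. Such an oracle is of no direct use for the exact problem, because a real clique may be hidden among many near-cliques.

There are two ways for near-cliques to be numerous. They may be \emph{spread}, meaning that no set of vertices lies in too many of them. Each vertex accounts for at most $d$ missing edges, so a few more random edges are then likely to complete one of them. A perturbed graph almost never sits at the exact point where a little more noise creates its first clique. In this case it is therefore safe to conclude that a clique exists already.

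Otherwise all near-cliques pass through a small family of \emph{cores}. We then keep each vertex with a small probability $q=n^{-O(\delta d)}$. Few cores survive, so the surviving near-cliques can all be hit by $O(\log n)$ vertices, and we can branch on these. A given clique survives with probability $q^k$. The total exponent is $O(\delta dk+k/d+1)$, which is $O(\sqrt\delta\,k+1)$ for $d\approx\delta^{-1/2}$.

\paragraph{More formal description.}
Fix a second noise rate $\rho$ that is much smaller than $n^{-\delta}$, and call a box \emph{ripe} if $G^{+\rho}$ has a clique in it with probability at least $1/2$. Section~\ref{sec:spread} shows that in a box that is not ripe, a random sample contains few disjoint near-cliques, even after any partial clique has been fixed. Section~\ref{sec:reduction} turns this into a test that accepts the boxes containing a clique and rejects those that are not ripe. The test works on every graph. The oracle gives only yes/no answers, so the test locates vertices by splitting the box into cells and not by inspecting near-cliques.

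The perturbation of the input is used only once, in Section~\ref{subsec:find}. There we show that the lexicographically first clique of a perturbed graph is unlikely to change under further noise $\rho$. The test then leads us to that clique.

\section{Spread Families of Near-Cliques}\label{sec:spread}

Let $\rho\in(0,1]$, and put
\begin{equation}\label{eq:Rq}
R:=\lceil 2k\rho^{-d}\rceil,\qquad q:=\frac1{4kR}.
\end{equation}

\begin{definition}
Let $D$ be a box of $\ell\ge1$ sets. A family $\mathcal B$ of transversals is \emph{spread} if $|\mathcal B|=R^\ell$ and each partial transversal $C$ is contained in at most $R^{\ell-|C|}$ members of $\mathcal B$. The box is \emph{ripe} if $G^{+\rho}$ has a clique in $D$ with probability at least $1/2$.
\end{definition}

A box that contains a clique of $G$ is ripe.

\begin{lemma}\label{lem:cores}
Let $\mathcal N$ be a family of transversals of a box of $\ell$ sets, $1\le\ell\le k$. If $\mathcal N$ has no spread subfamily, then there is a family $\mathcal C$ of nonempty partial transversals such that every member of $\mathcal N$ contains a member of $\mathcal C$, and
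\[
\sum_{C\in\mathcal C}q^{|C|}\le\frac12 .
\]
\end{lemma}

\begin{proof}
Choose $\mathcal B\subseteq\mathcal N$ maximal such that each partial transversal $C$, including the empty one, lies in at most $R^{\ell-|C|}$ members of $\mathcal B$. Call $C$ \emph{saturated} if equality holds, and let $\mathcal C$ consist of the saturated partial transversals. As $\mathcal B$ is not spread, $|\mathcal B|<R^\ell$, so the empty set is not saturated.

A member of $\mathcal B$ is itself saturated. By maximality, a member of $\mathcal N\setminus\mathcal B$ contains a saturated set. Each member of $\mathcal B$ contains exactly one partial transversal with a given index set $I'$. Hence at most $|\mathcal B|/R^{\ell-|I'|}\le R^{|I'|}$ saturated sets have index set $I'$, and
\[
\sum_{C\in\mathcal C}q^{|C|}\le\sum_{I'\neq\emptyset}(qR)^{|I'|}=\Big(1+\frac1{4k}\Big)^{\ell}-1\le e^{1/4}-1<\frac12.\qedhere
\]
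\end{proof}

\begin{lemma}\label{lem:sprinkle}
If a box of $\ell$ sets, $1\le \ell\le k$, contains a spread family $\mathcal B$ of $d$-near-cliques, then it is ripe.
\end{lemma}

\begin{proof}
Let $A$ be the set of edges added in $G^{+\rho}$, and define
\[
X:=\sum_{Y\in\mathcal B}\rho^{-|M(Y)|}\cdot\mathbf 1\big[M(Y)\subseteq A\big].
\]
If $X>0$, then $G^{+\rho}$ has a clique in the box. We have $\mathbb E X=R^\ell$. Since $M(Y)\cap M(Y')=M(Y\cap Y')$, the bound~\eqref{eq:sparse} gives
\[
\mathbb E X^2=\sum_{Y,Y'\in\mathcal B}\rho^{-|M(Y\cap Y')|}
\le\sum_{Y\in\mathcal B}\ \sum_{C\subseteq Y}R^{\ell-|C|}\rho^{-d|C|}
=R^{2\ell}\Big(1+\frac{\rho^{-d}}R\Big)^{\ell}\le R^{2\ell}e^{1/2}.
\]
Here we grouped the sets $Y'$ according to $C=Y\cap Y'$, and used $\rho^{-d}/R\le1/(2k)$. By Cauchy--Schwarz, $\Pr[X>0]\ge(\mathbb E X)^2/\mathbb E X^2\ge e^{-1/2}>1/2$.
\end{proof}

\begin{lemma}\label{lem:sample}
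Let $D$ be a box of $k$ sets that is not ripe, and let $L\ge1$. Let $W\subseteq V$ contain each vertex independently with probability $q$. With probability at least $1-(n+1)^k2^{-L}$, there is no partial clique $J$ with $|J|<k$ for which $D/J$ has $L$ pairwise disjoint $d$-near-cliques inside $W$.
\end{lemma}

\begin{proof}
Fix $J$. A clique of $G^{+\rho}$ in $D/J$ extends by $J$ to a clique in $D$, so $D/J$ is not ripe. By Lemma~\ref{lem:sprinkle}, its $d$-near-cliques have no spread subfamily. Let $\mathcal C$ be the family that Lemma~\ref{lem:cores} provides for them.

If $W$ contains $L$ pairwise disjoint $d$-near-cliques of $D/J$, then it contains pairwise disjoint sets $C_1,\dots,C_L\in\mathcal C$. A fixed sequence of disjoint sets lies in $W$ with probability $\prod_j q^{|C_j|}$. So the event has probability at most $\big(\sum_{C\in\mathcal C}q^{|C|}\big)^L\le2^{-L}$. There are at most $(n+1)^k$ choices of $J$.
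\end{proof}

\section{Reduction from Smoothed $k$-Clique to Near-Clique Detection}\label{sec:reduction}

In this section we are given a $d$-oracle. Until the proof of Theorem~\ref{thm:reduction} we assume that it never errs. We set
\[
p:=n^{-\delta},\qquad \rho:=n^{-2\delta},
\]
take $R$ and $q$ from~\eqref{eq:Rq}, and let
\[
T:=\lceil n^{1/k}\rceil,\qquad \tau:=\lceil 3q^{-k}\ln n\rceil,\qquad L:=\big\lceil\log_2\big(\tau\,(n+1)^kn^3\big)\big\rceil .
\]
Note that $\tau=O(n^{2\delta dk}\log n)$, $L=O(\log n)$, and $n\le T^k\le2^kn$.

\subsection{The reduction}

The procedure $\Explore(J,B)$ takes a partial clique $J$ and a box $B=(B_i)_{i\in I}$, where $I$ consists of the indices that $J$ does not use. It applies the first of the following rules that fits.
\begin{enumerate}
\item[(E1)] If $I=\emptyset$, accept.
\item[(E2)] If some $B_i$ is empty, reject.
\item[(E3)] If some $B_i$ is a singleton $\{v\}$, add $v$ to $J$, drop the index $i$, restrict the other sets to the neighbors of $v$, and return the answer of $\Explore$ on the result.
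\item[(E4)] Split each $B_i$ into at most $T$ nonempty \emph{parts} of size at most $\lceil|B_i|/T\rceil$. A \emph{cell} is a box obtained by choosing one part of each $B_i$. Call the oracle on every cell. Greedily pick a maximal family $\mathcal F$ of accepted cells no two of which share a part.

If $|\mathcal F|\ge L$, accept. Otherwise, for each part $P\subseteq B_i$ that occurs in a cell of $\mathcal F$, call $\Explore$ with $B_i$ replaced by $P$ and everything else unchanged. Accept if and only if one of these calls accepts.
\end{enumerate}

The procedure $\Test(D)$ takes a box $D=(D_i)_{i\in[k]}$ and runs $\tau$ independent trials. Each trial samples a set $W\subseteq V$, keeping every vertex with probability $q$, and calls $\Explore\big(\emptyset,(D_i\cap W)_{i\in[k]}\big)$. The test accepts if some trial accepts.

In every recursive call, $J$ is a partial clique of $D$, and each $B_i$ is contained both in $W$ and in the corresponding set of $D/J$. This holds initially, and (E3) and (E4) preserve it.

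\begin{lemma}\label{lem:time}
$\Test$ makes at most $n^{2\delta dk+1+o(1)}$ oracle calls, and its other work takes time $n^{2\delta dk+3+o(1)}$.
\end{lemma}

\begin{proof}
Follow a branch of the recursion of $\Explore$. The sets $B_i$ never grow. After $B_i$ has been replaced by one of its parts $k$ times, its size is at most $\lceil n/T^k\rceil=1$. Rule (E4) applies only when all sets have at least two elements. So the branch contains at most $k^2$ descents through (E4), and at most $k$ through (E3).

Rule (E4) makes at most $kL$ recursive calls. The recursion tree therefore has $O\big((kL)^{k^2}\big)=n^{o(1)}$ nodes. Each node makes at most $T^k=O(n)$ oracle calls and does $O(n^3)$ other work. Now multiply by $\tau$.
\end{proof}

\subsection{The completeness}

\begin{lemma}\label{lem:complete}
If $D$ contains a clique, then $\Test(D)$ accepts with probability at least $1-n^{-3}$.
\end{lemma}

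\begin{proof}
We first show, by induction from the leaves of the recursion, that $\Explore(J,B)$ accepts whenever $B$ contains a clique $Y$. This is clear for (E1), and (E2) cannot apply. In (E3) we have $v\in Y$, and $Y\setminus\{v\}$ is a clique in the new box.

In (E4), the oracle accepts the cell that contains $Y$. By maximality, this cell has a part $P$ in common with a member of $\mathcal F$, possibly itself. Either the procedure accepts at once, or it makes the recursive call for $P$, whose box still contains $Y$.

A fixed clique of $D$ lies in $W$ with probability $q^k$. So all trials miss it with probability at most $(1-q^k)^\tau\le n^{-3}$.
\end{proof}

\subsection{The soundness}

\begin{lemma}\label{lem:sound}
If $D$ is not ripe, then $\Test(D)$ accepts with probability at most $n^{-3}$.
\end{lemma}

\begin{proof}
As $D$ contains no clique, (E1) never applies. So a trial accepts only if some call $\Explore(J,B)$ finds $|\mathcal F|\ge L$ in (E4). Every cell in $\mathcal F$ was accepted by the oracle, and hence contains a $d$-near-clique. These cells share no part, so the near-cliques are pairwise disjoint. They are transversals of $D/J$ and lie in $W$. By Lemma~\ref{lem:sample}, this happens in some trial with probability at most $\tau(n+1)^k2^{-L}\le n^{-3}$.
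\end{proof}

\subsection{Improvement to finding a clique}\label{subsec:find}

Let $D=(V_1,\dots,V_k)$ be a partition of $V$ into $k$ possibly empty classes. For a graph $H$ on $V$, let $\first(H)$ be its lexicographically first clique $(v_1,\dots,v_k)$ in $D$, and let $\first(H)=\bot$ if it has none. Call $G$ \emph{stable} for $D$ if
\[
\Pr\big[\first(G^{+\rho})\neq\first(G)\big]<\frac12 .
\]

\begin{lemma}\label{lem:stable}
For every $G_0$ and every $D$, the graph $G=G_0^{+p}$ is stable for $D$ with probability at least $1-k^2n^{-\delta}$.
\end{lemma}

\begin{proof}
Let $G'=G^{+\rho}$, and condition on $G'$. Different pairs of vertices are treated independently. So an edge of $G'$ that is not in $G_0$ is absent from $G$ with conditional probability
\[
\frac{(1-p)\rho}{p+(1-p)\rho}\le\frac\rho p=n^{-\delta}.
\]
Since $G\subseteq G'$, we have $\first(G)=\first(G')$ unless $\first(G')$ is a clique with an edge absent from $G$. Hence $\Pr[\first(G)\ne\first(G')]\le\binom k2n^{-\delta}$. Markov's inequality, applied to the conditional probability of this event given $G$, finishes the proof.
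\end{proof}

The procedure $\Find(D)$ outputs ``no'' if $\Test(D)$ rejects. Otherwise, for $i=1,\dots,k$, it lets $u_i$ be the first vertex $u\in V_i$ for which $\Test$ accepts the box
\begin{equation}\label{eq:prefix}
\big(\{u_1\},\dots,\{u_{i-1}\},\{u\},V_{i+1},\dots,V_k\big).
\end{equation}
If all the $u_i$ exist and form a clique, it outputs this clique. If not, it outputs ``?''. It calls $\Test$ at most $n+1$ times.

\begin{lemma}\label{lem:find}
If $G$ is stable for $D$, then $\Find(D)$ outputs ``?'' with probability at most $(n+1)n^{-3}$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:complete} and~\ref{lem:sound}, outside an event of the stated probability, every tested box that contains a clique is accepted and every tested box that is not ripe is rejected. Assume that this is so.

If $\first(G)=\bot$, then stability says that $D$ is not ripe, and the output is ``no''. Suppose that $\first(G)=(v_1,\dots,v_k)$. Then $D$ is accepted. Assume inductively that $u_j=v_j$ for all $j<i$. For $u=v_i$, the box~\eqref{eq:prefix} contains a clique and is accepted. For $u<v_i$, a clique of $G^{+\rho}$ in this box would precede $\first(G)$. By stability such a clique appears with probability less than $1/2$, so the box is not ripe and is rejected. Hence $u_i=v_i$, and the output is $\first(G)$.
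\end{proof}

\begin{theorem}\label{thm:reduction}
If there is a bounded-error $d$-oracle that runs in time $O(n^a)$, where $a\ge2$, then
\[
\ex(k,\delta)\le 2\delta dk+a+2 .
\]
\end{theorem}

\begin{proof}
We use color coding~\cite{AYZ95}. Draw $\kappa=\lceil k^k\ln n\rceil$ independent uniform colorings $V\to[k]$, and run $\Find$ on each of the resulting partitions. If some run returns a clique, output it. If all runs return ``no'', output ``no''. Otherwise output ``?''.

For (S1), fix a $k$-clique of $G$. It is a transversal of a random partition with probability at least $k^{-k}$, so it is a transversal of one of our partitions with probability at least $1-1/n$. By Lemma~\ref{lem:complete}, that run returns ``no'' with probability at most $n^{-3}$.

For (S2), note that the colorings are independent of the noise. By Lemmas~\ref{lem:stable} and~\ref{lem:find}, some run returns ``?'' with probability at most $\kappa\big(k^2n^{-\delta}+(n+1)n^{-3}\big)$. This tends to $0$ and does not depend on $G_0$.

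There are $O(n\log n)$ calls to $\Test$. By Lemma~\ref{lem:time}, the running time is $n^{2\delta dk+a+2+o(1)}$. If the oracle is randomized, we repeat each call $O(\log n)$ times and take the majority. Then all answers conform to Definition~\ref{def:near} with probability at least $1-1/n$, and the time bound is unchanged.
\end{proof}

\section{Approximation Lower Bounds}\label{sec:lower}

It remains to build $d$-oracles from approximation algorithms.

\subsection{The Parameterized Inapproximability Hypothesis}

The next construction combines checking random blocks, as in birthday repetition~\cite{AIM14}, with the use of polynomial evaluations to enforce exact consistency, as in~\cite{KLM19,CLZ26}.

\begin{lemma}\label{lem:csp}
Suppose that an algorithm running in time $f(m)N^{c_0}$, where $c_0\ge1$, distinguishes $2$-CSP instances of value $1$ from instances of value at most $7/8$. Then for all $k$ and $d$ there is a $d$-oracle that runs in time $O\big(n^{3c_0(k/d+1)}\big)$.
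\end{lemma}

\begin{proof}
Let $(D_i)_{i\in I}$ be a box of $\ell\le k$ nonempty sets, and put $t=\lceil\ell/d\rceil$. Let $Q$ be the least power of two with $Q\ge\max\{4d,n^{1/d}\}$. Assign to the vertices $v\in V$ distinct polynomials $P_v\in\mathbb F_Q[x]$ of degree less than $d$, and fix $\Lambda\subseteq\mathbb F_Q$ with $|\Lambda|=4d$. We define a $2$-CSP as follows.
\begin{itemize}
\item For each sequence $\sigma\in I^{2t}$ there is a variable $X_\sigma$. Its domain consists of the partial cliques whose index set is the set of entries of $\sigma$. If one of these domains is empty, the box has no clique and we reject immediately.
\item For each $\alpha\in\Lambda$ there is a variable $Z_\alpha$ with domain $\mathbb F_Q^I$.
\item For each pair $(\sigma,\alpha)$ there is a constraint. It requires $P_v(\alpha)=Z_\alpha[i]$ for every entry $i$ of $\sigma$, where $v$ is the vertex of $X_\sigma$ in $D_i$.
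\end{itemize}
The number of variables is bounded in terms of $k$ and $d$. The domains have size at most $n^{2k/d+2}$ and $Q^k=O(n^{k/d})$, respectively. So the instance can be written down in time $O(n^{3k/d+3})$. The oracle runs the assumed algorithm on it.

\emph{Completeness.} If $(v_i)_{i\in I}$ is a clique, let each $X_\sigma$ be its restriction, and let $Z_\alpha[i]=P_{v_i}(\alpha)$. All constraints hold.

\emph{Soundness.} Take an assignment that satisfies more than $7/8$ of the constraints. We must exhibit a $d$-near-clique. Call $\sigma$ \emph{good} if more than $5/8$ of its $4d$ constraints hold. Every other $\sigma$ violates at least $3/8$ of its constraints, so less than $1/3$ of the sequences are not good.

For two good sequences $\sigma$ and $\sigma'$, there are more than $d$ points $\alpha$ at which both constraints hold. Suppose that they have a common entry $i$, and let $v,v'\in D_i$ be their vertices. Then $P_v$ and $P_{v'}$ agree at more than $d$ points, so $v=v'$. Consequently there is a transversal $Y=(y_i)_{i\in I}$ that contains $X_\sigma$ for every good $\sigma$.

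Suppose that $Y$ is not a $d$-near-clique. Then there is a nonempty $U\subseteq I$ such that for each $i\in U$, more than $d$ other indices $j\in U$ have $y_j$ non-adjacent to $y_i$. In particular $|U|>d$. Choose $\sigma$ uniformly at random. Its first $t$ entries include some $i\in U$ with probability at least $1-(1-d/\ell)^t\ge1-1/e$. Given the first $t$ entries and such an $i$, the last $t$ entries include some $j\neq i$ with $y_j$ non-adjacent to $y_i$, again with probability at least $1-1/e$. When both happen, $\sigma$ is not good, because the value of $X_\sigma$ is a partial clique. But $(1-1/e)^2>1/3$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:pih}
If some FPT algorithm distinguishes $2$-CSP instances of value $1$ from instances of value at most $7/8$, and in particular if PIH fails, then there is a constant $c$ such that
\[
\ex(k,\delta)\le c\,\big(\sqrt\delta\,k+1\big)\qquad\text{for all $k\ge2$ and all rational $\delta\in(0,1]$.}
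\]
\end{theorem}

\begin{proof}
Let $d=\lceil\delta^{-1/2}\rceil$, so that $1/d\le\sqrt\delta$ and $\delta d\le2\sqrt\delta$. By Lemma~\ref{lem:csp} and Theorem~\ref{thm:reduction},
\[
\ex(k,\delta)\le2\delta dk+3c_0\Big(\frac kd+1\Big)+2\le(3c_0+4)\big(\sqrt\delta\,k+1\big).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:pih}
PIH, with $\varepsilon=1/8$, follows from each of the following statements.
\begin{enumerate}
\item The Smoothed Clique Hypothesis.
\item There is no constant $c$ such that, for every $k\ge3$, some $O(n^{c\sqrt k})$-time algorithm decides with success probability $1-o(1)$ whether $G(n,n^{-2/(k-1)})$ has a $k$-clique.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that the conclusion fails, and take $c$ from Theorem~\ref{thm:pih}. Given $\gamma>0$, choose $\delta$ with $c\sqrt\delta<\gamma$. Then $\ex(k,\delta)<\gamma k$ for all large $k$, so the first statement fails. For the second, take $\delta=2/(k-1)$ and let $G_0$ be the empty graph.
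\end{proof}

\subsection{Gap Clique}

$(K,s)$-Gap Clique can be solved by trying all sets of $s+1$ vertices. The next theorem says that this is optimal up to a constant factor in the exponent, for every $K$. Its assumption holds with $C=3$ if the Erd\H os--R\'enyi problem in Corollary~\ref{cor:pih} has no algorithms of exponent $o(k)$. The oracle below is the disperser product of~\cite{CCK20}, with an explicit disperser.

\begin{theorem}\label{thm:enum}
Suppose that $\gamma:=\limsup_k \ex(k,C/k)/k>0$ for some integer $C\ge1$. Then there are $\beta>0$ and $s_0$ such that, for all $K>s\ge s_0$, no randomized algorithm solves $(K,s)$-Gap Clique on $N$-vertex graphs in time $O(N^{\beta s})$.
\end{theorem}

\begin{proof}
Exhaustive search gives $\gamma\le1$, so $\lambda:=\ln(4C/\gamma)>1$. Let $s\ge\lambda$, and put $b=\lfloor s/\lambda\rfloor\ge s/(2\lambda)$. Suppose that $(K,s)$-Gap Clique is solvable in time $O(N^a)$ with $a\ge2$. For each $k\ge\max\{2,C\}$ we build a $d$-oracle with
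\[
d:=\lceil e^{-\lambda}k\rceil+b^K .
\]

Given a box $(D_i)_{i\in I}$, assign a word $w_i\in[b]^K$ to each $i\in I$, using each word at most $k/b^K+1$ times. For $x\in[K]$, let $I_x=\{i\in I: w_i[x]=1\}$. Then $|I_x|\le k/b+b^K$. Any $s$ of the sets $I_x$ cover all but at most
\[
(b-1)^sb^{K-s}\,(k/b^K+1)\le e^{-s/b}k+b^K\le d
\]
indices of $I$.

Define a graph $H$ whose vertices are the pairs $(x,Y)$, where $x\in[K]$ and $Y$ is a partial clique with index set $I_x$. Join $(x,Y)$ and $(x',Y')$ if $x\ne x'$ and $Y\cup Y'$ is a partial clique. A clique in the box gives a $K$-clique in $H$.

Conversely, the union of $s$ pairwise adjacent vertices of $H$ is a partial clique that misses at most $d$ indices. Extend it arbitrarily to a transversal. Every non-adjacent pair of this transversal contains one of the at most $d$ added vertices. In any subgraph of the graph of non-adjacent pairs, a vertex that was not added has degree at most $d$, and if all vertices were added, then all degrees are less than $d$. So the transversal is a $d$-near-clique.

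Running the assumed algorithm on $H$ therefore gives a $d$-oracle with time $O\big(n^{a(k/b+b^K)}\big)$. By Theorem~\ref{thm:reduction},
\[
\ex(k,C/k)\le2Cd+a\,(k/b+b^K)+2 .
\]
Divide by $k$ and let $k\to\infty$. We obtain $\gamma\le2Ce^{-\lambda}+a/b=\gamma/2+a/b$, and hence $a\ge\gamma s/(4\lambda)$. The theorem follows with $\beta=\gamma/(8\lambda)$ and any $s_0\ge\max\{\lambda,2/\beta\}$.
\end{proof}

\subsection{Comparison with the worst case}

\begin{proposition}\label{prop:padding}
For every $\delta$ and every $k\ge4/\delta+1$,
\[
\ex(k,\delta)\le \ex(k)\le\frac3\delta\cdot\max\{\ex(k,\delta),2\}.
\]
\end{proposition}

\begin{proof}
For the first inequality, repeat a worst-case algorithm $\log n$ times and answer ``no'' if it finds nothing.

For the second, let $H$ be a graph on $m$ vertices. Add isolated vertices to obtain a graph $G_0$ on $n=\lceil m^{3/\delta}\rceil$ vertices. Generate $G=G_0^{+p}$, where $p=n^{-\delta}\le m^{-3}$; rounding $p$ to $O(\log n)$ bits changes the distribution negligibly. The noise adds an edge inside $V(H)$ with probability at most $m^2p\le1/m$. The expected number of $k$-cliques of $G$ with exactly $j\ge1$ new vertices is at most
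\[
n^jm^{k-j}p^{\,j(k-j)+\binom j2}
=\big(m\,p^{\,j/2}\big)^{k-j}\,\big(n\,p^{(k-1)/2}\big)^{j}\le n^{-j},
\]
because $mp^{1/2}\le1$ and $\delta(k-1)\ge4$. So with probability $1-o(1)$, the graphs $G$ and $H$ have the same $k$-cliques. If $H$ has one, then by (S1) and (S2) a smoothed algorithm finds one in $G$ with probability $1-o(1)$. Generating $G$ takes time $n^{2+o(1)}$.
\end{proof}

\section{Conclusion and Discussion}\label{sec:conclusion}

We have shown that a constant gap for $2$-CSP can be extracted from exact $k$-Clique, provided that the hardness of $k$-Clique withstands a small amount of noise. In terms of the slope $\sigma(\delta):=\limsup_k \ex(k,\delta)/k$, our results read
\[
\text{Clique Hypothesis}\ \Longrightarrow\ \sigma(\delta)=\Omega(\delta),
\qquad\qquad
\text{PIH fails}\ \Longrightarrow\ \sigma(\delta)=O(\sqrt\delta).
\]
The square root comes from balancing the cost $k/d$ of the oracle against the cost $\delta dk$ of sampling. The lower bound comes from padding with isolated vertices, which is a crude way to shield an instance from noise. Shielding it at a loss smaller than $1/\sqrt\delta$ would base PIH on a worst-case assumption.

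\begin{openproblem}
Does the Clique Hypothesis imply that $\sigma(\delta)/\sqrt\delta$ is unbounded as $\delta\to0$?
\end{openproblem}

Deriving PIH from $\W\ne\FPT$ seems to need a different idea. That assumption allows $\ex(k)$ to grow arbitrarily slowly, while our reduction spends an exponent of order $\sqrt\delta\,k$.

\end{document}
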